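\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{question}{Question}

\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\tens}{\otimes}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cst}{\mathrm{C}^*}
\newcommand{\B}[1]{\mathrm{B}(#1)}
\newcommand{\M}[1]{\mathrm{M}(#1)}
\newcommand{\cX}{\mathfrak{X}}
\newcommand{\cY}{\mathfrak{Y}}
\newcommand{\cH}{\mathfrak{H}}
\newcommand{\AP}{\mathbb{AP}}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Residual finite dimensionality of universal quantum groups]
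{Residual finite dimensionality of universal compact quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $\cst$-algebra $A_u(n)$ of the universal unitary quantum group
is residually finite dimensional for every $n\geq10$. For these $n$ this confirms
a hypothesis made by So{\l}tan in connection with the quantum Bohr
compactification. The same holds for the free orthogonal algebras $A_o(n)$ with
$n\geq10$ and the quantum permutation algebras $A_s(N)$ with $N\geq100$. We also
show that all these $\cst$-algebras have the lifting property. Both results
follow from a dilation theorem for approximate magic unitaries.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $B$ be a unital $\cst$-algebra. A matrix $u\in M_n(B)$ is \emph{biunitary} if
both $u$ and its transpose $u^\top$ are unitary. A matrix $p\in M_N(B)$ is a
\emph{magic unitary} if its entries are projections and each row and each column
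adds up to $I$. We write $A_u(n)$, $A_o(n)$ and $A_s(N)$ for the universal
$\cst$-algebras generated, respectively, by the entries of a biunitary, of a
biunitary with self-adjoint entries, and of a magic unitary. They were introduced
by S.~Wang (\cite{free,sym}) and describe the free unitary, free orthogonal and
quantum permutation groups. Every compact matrix quantum group of Kac type is
described by a quotient of some $A_u(n)$, so these algebras are the quantum
counterparts of the full $\cst$-algebras of free groups.

Two basic facts about the algebra $\cst(\FF_n)$ are that it is \emph{residually
finite dimensional}, i.e.~its finite dimensional representations separate its
elements (Choi, \cite{choi}), and that it has the \emph{lifting property},
i.e.~each unital completely positive map from it to a quotient $B/J$ lifts to a
unital completely positive map into $B$ (Kirchberg, \cite{kir}). In his work on
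the quantum Bohr compactification, P.M.~So{\l}tan put forward the hypothesis that
$A_u(n)$ is residually finite dimensional too (\cite[Section 4.4]{qbc}). The
finite dimensional representations of $A_u(n)$ are precisely the data from which
the Bohr compactification of the dual discrete quantum group is built. The
hypothesis says that these data determine the universal norm.

The closest earlier result is due to A.~Chirvasitu (\cite{chir,chir2}). He proved
that finite dimensional representations separate the elements of the dense Hopf
$*$-subalgebras of $A_u(n)$ and $A_o(n)$. The same was shown for $A_s(N)$ in
\cite{bcf}; see also \cite{bcv} for the Connes embedding property. These theorems
give maximal almost periodicity of the duals but, as is pointed out in
\cite{chir}, they do not settle the question about the $\cst$-algebras. The
difference is substantial. The groups $\mathrm{SL}_3(\ZZ)$ and $\FF_2\times\FF_2$
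are residually finite, yet their full $\cst$-algebras are not residually finite
dimensional (by \cite{bekka} and \cite{mip} respectively). As far as we know,
So{\l}tan's hypothesis has remained open for every $n\geq3$.

In this paper we prove the following statement (Theorem \ref{main}).
\medskip

{\em For $n\geq10$ and $N\geq100$ the $\cst$-algebras $A_u(n)$, $A_o(n)$ and
$A_s(N)$ are residually finite dimensional and have the lifting property.}
\medskip

Our estimates do not reach smaller sizes. In particular the hypothesis is left
open for $3\leq n\leq9$.

Choi's proof compresses a unitary to a finite dimensional subspace and dilates
the resulting contraction to a unitary of twice the size. No such formula is
available for biunitaries or magic unitaries, because rows and columns have to be
completed simultaneously. We proceed differently. Instead of cutting off a magic
unitary $p$ sharply, we deform it slowly along the segment
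$tp_{ij}+(1-t)\frac1NI$, where $t$ is a finite rank operator which almost commutes
with $p$. We then show that the matrices on this segment with $t<1$ dilate to
magic unitaries in finitely many steps, and that the dilation survives small
perturbations. This use of quasicentral approximate units goes back to Arveson
(\cite{arv}), Voiculescu (\cite{voi}), and Loring and Shulman (\cite{ls}). The new
ingredient is the dilation.

The paper is organized as follows. In Section \ref{dil} we construct the
dilation. Its last step, described in Subsection \ref{partial}, glues a partial
magic unitary to its transpose. Subsections \ref{thin} and \ref{moment} provide
the two steps which make the gluing possible, and Subsection \ref{dilthm}
contains the dilation theorem. In Section \ref{rfd} we pass from magic unitaries
to biunitaries and prove the main result. Section \ref{cons} gives applications
to canonical Kac quotients, almost periodic elements and stability. A computation
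with scalar matrices is deferred to the Appendix.

The algebra of complex $n\times n$ matrices is denoted by $M_n$, the standard
basis of $\CC^n$ by $(e_i)$ and the matrix units by $(e_{ij})$. Projections are
self-adjoint. We shall often use the fact that if a finite sum of projections is a
projection, then the summands are mutually orthogonal.

\section{Dilation to magic unitaries}\label{dil}

Throughout this section $N\geq100$ and indices run through $\{1,\ldots,N\}$. Let
$B\subset\B{H}$ be a unital $\cst$-algebra. By a \emph{$B$-space} we mean the
tensor product of a finite dimensional Hilbert space with $H$. An \emph{operator}
between $B$-spaces will always mean a matrix with entries in $B$. Our
constructions use only algebraic operations, norm limits and continuous
functional calculus, so they never lead out of this class.

\subsection{Partial magic unitaries}\label{partial}

\begin{defn}
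A \emph{partial magic unitary} on a $B$-space is an $N\times N$ matrix of
projections on this space, all of whose row sums and column sums are projections.
\end{defn}

Such matrices are called submagic in \cite{bs}. The next lemma describes a
situation in which they can be completed.

\begin{lem}\label{double}
Let $L$ and $G$ be $B$-spaces and let $p$ be a partial magic unitary on
$L\oplus G$ such that
\[
\sum_jp_{ij}=I_L\oplus\rho_i',\qquad\sum_ip_{ij}=I_L\oplus\gamma_j',\qquad
\rho_i'\gamma_i'=0
\]
for all $i,j$. Then there is a magic unitary on $L\oplus G\oplus L$ whose entries
have the same compressions to the first summand as those of $p$.
\end{lem}

\begin{proof}
Let $p$ act on the first two summands and let $\tilde p$ be its copy acting on
the third and the second summand. Put
\[
u_{ij}=p_{ij}+\tilde p_{ji}+\delta_{ij}\left(I_G-\rho_i'-\gamma_i'\right).
\]
The $i$-th row of $u$ adds up to
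$I_L\oplus(\rho_i'+\gamma_i'+I_G-\rho_i'-\gamma_i')\oplus I_L=I$ and so does the
$i$-th column. All terms in these sums are projections, so they are mutually
orthogonal and each $u_{ij}$ is a projection. The last two terms in the formula
for $u_{ij}$ vanish on the first summand.
\end{proof}

\subsection{Thin systems}\label{thin}

We begin with a standard fact about pairs of projections.

\begin{lem}\label{two}
Let $a,b,\omega$ be projections in a unital $\cst$-algebra such that
$\omega\leq a$, $\omega\leq b$ and $\|ab-\omega\|\leq\theta<1$. Then the range
projection $a\vee b$ of $a+b$ belongs to this algebra. Moreover, with
$g=a\vee b-a$ and $g'=a\vee b-b$, we have
\[
(1-\theta)(a\vee b)\leq a+b,\qquad(1-\theta^2)g\leq(I-a)b(I-a),\qquad
\|gg'\|\leq\theta.
\]
\end{lem}

\begin{proof}
The projection $\omega$ is central in $\cst(I,a,b,\omega)$. By the theory of two
projections (\cite{halmos}), an irreducible representation of this algebra is
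either one dimensional, or it is two dimensional, annihilates $\omega$ and maps
$a,b$ to the projections onto two lines making an angle $\phi$ with
$0<\cos\phi\leq\theta$. In the second case the eigenvalues of $a+b$ are
$1\pm\cos\phi$. Thus the spectrum of $a+b$ lies in $\{0\}\cup[1-\theta,2]$, which
gives the first assertion and the first inequality. The other two inequalities
are obvious in one dimensional representations. In two dimensional ones we have
$g=I-a$, $g'=I-b$, $gbg=(\sin^2\phi)g$ and $\|gg'\|=\cos\phi$.
\end{proof}

\begin{defn}\label{defThin}
Let $F$ be a $B$-space. Projections $\rho_1,\ldots,\rho_N$,
$\gamma_1,\ldots,\gamma_N$ on $F$ form a \emph{thin system} if
\begin{enumerate}
  \item $\sum_i\rho_i=\sum_j\gamma_j$ and this operator, denoted by $s$,
  satisfies $\|s\|<2.1$,
  \item for all $i,j$ there is a projection $\omega_{ij}$ dominated by both
  $\rho_i$ and $\gamma_j$ such that $\|\rho_i\gamma_j-\omega_{ij}\|<0.2$.
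\end{enumerate}
\end{defn}

One should think of $\rho_i$ and $\gamma_j$ as the parts of $F$ which are already
occupied in the $i$-th row and $j$-th column. We want to fill the remaining parts
\[
r_i=I-\rho_i,\qquad c_j=I-\gamma_j,
\]
without using the diagonal. First we do this with positive operators in place of
projections.

\begin{prop}\label{Omega}
For any thin system on $F$ there are positive operators $\Omega_{ij}$ on $F$, with
$\Omega_{ii}=0$, such that
\begin{enumerate}
  \item\label{O1} $\sum_j\Omega_{ij}=r_i$ and $\sum_i\Omega_{ij}=c_j$,
  \item\label{O2} $\|\Omega_{ij}\|\leq1.13/N$,
  \item\label{O3} the operator matrix
  $\left[\Omega_{ij}-r_i(NI-s)^{-1}c_j\right]_{i,j}$ has norm at most $0.2$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $d_{ii}=0$ and for $i\neq j$ let
\[
d_{ij}=I-\rho_i\vee\gamma_j,\qquad g_{ij}=r_i-d_{ij},\qquad
g'_{ij}=c_j-d_{ij},\qquad h_{ij}=g_{ij}g'_{ij}=r_ic_j-d_{ij}.
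\]
By Lemma \ref{two} we have $0.96\,g_{ij}\leq r_i\gamma_jr_i$ and
$h_{ij}h_{ij}^*\leq0.04\,g_{ij}$. Therefore
\begin{equation}\label{gh}
\Bigl\|\sum_{j\neq i}g_{ij}\Bigr\|\leq2.2,\qquad
\Bigl\|\sum_{j\neq i}h_{ij}h_{ij}^*\Bigr\|^{1/2}\leq0.3
\end{equation}
for every $i$. The same bounds hold for $\sum_{i\neq j}g'_{ij}$ and
$\sum_{i\neq j}h_{ij}^*h_{ij}$.

Let $\cX$ be the real Banach space of families $\xi=(\alpha_i,\beta_j)_{i,j}$ of
self-adjoint operators on $F$ satisfying
\[
\alpha_i=r_i\alpha_ir_i,\qquad\beta_j=c_j\beta_jc_j,\qquad
\sum_i\alpha_i=\sum_j\beta_j,
\]
with the maximum norm. For $\xi\in\cX$ put $\mu=\frac1N\sum_i\alpha_i$ and
\[
Z_{ij}=\alpha_i+\beta_j-\mu,\qquad\Lambda_{ij}(\xi)=d_{ij}Z_{ij}d_{ij}.
\]
Then $\|Z_{ij}\|\leq3\|\xi\|$. The row and column sums of the matrix
$\left[\frac1N\Lambda_{ij}(\xi)\right]$ form an element $\mathcal{S}\xi$ of $\cX$.
We claim that $\|\mathcal{S}\xi-\xi\|\leq\frac14\|\xi\|$.

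Let $\|\xi\|=1$ and fix $i$. Since $\sum_jr_iZ_{ij}r_i=N\alpha_i$, we have
\[
N\alpha_i-\sum_j\Lambda_{ij}(\xi)=r_iZ_{ii}r_i+
\sum_{j\neq i}\left(r_iZ_{ij}r_i-d_{ij}Z_{ij}d_{ij}\right).
\]
The first term has norm at most $3$. In the sum we write $Z_{ij}=z+\beta_j$, where
$z=\alpha_i-\mu$ does not depend on $j$ and $\|z\|\leq2$. The contribution of $z$
is
\[
\sum_{j\neq i}\left(g_{ij}zr_i+r_izg_{ij}-g_{ij}zg_{ij}\right)
\]
and by \eqref{gh} its norm is at most $3\cdot2.2\cdot2=13.2$. As
$\beta_j=c_j\beta_jc_j$, the contribution of the $\beta_j$ is
\[
\sum_{j\neq i}\left(h_{ij}\beta_jr_i+d_{ij}\beta_jh_{ij}^*\right).
\]
By \eqref{gh} and the inequality
$\|\sum x_jy_j\|\leq\|\sum x_jx_j^*\|^{1/2}\|\sum y_j^*y_j\|^{1/2}$ its norm is at
most $0.6\sqrt N$. Columns are treated in the same way. Since
$16.2/N+0.6/\sqrt N<\frac14$, the claim follows. Thus $\mathcal{S}$ is invertible
and $\|\mathcal{S}^{-1}\|\leq\frac43$.

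The operators
\[
r_i-\frac1N\sum_jd_{ij}=\frac1N\Bigl(r_i+\sum_{j\neq i}g_{ij}\Bigr),\qquad
c_j-\frac1N\sum_id_{ij}=\frac1N\Bigl(c_j+\sum_{i\neq j}g'_{ij}\Bigr)
\]
form an element $\xi_0\in\cX$ with $\|\xi_0\|\leq3.2/N$. Define
\[
\Omega_{ij}=\frac1N\left(d_{ij}+f_{ij}\right),\qquad
f_{ij}=\Lambda_{ij}(\mathcal{S}^{-1}\xi_0).
\]
Then \eqref{O1} holds and $\Omega_{ii}=0$. Moreover $f_{ij}=d_{ij}f_{ij}d_{ij}$ is
self-adjoint with $\|f_{ij}\|\leq12.8/N\leq0.13$. This gives positivity and
\eqref{O2}.

Finally, setting $h_{ii}=0$, we can write the matrix in \eqref{O3} as
\[
\frac1N[f_{ij}]-\frac1N[h_{ij}]-\frac1N[\delta_{ij}r_ic_i]
-\left[r_i\left((NI-s)^{-1}-N^{-1}I\right)c_j\right].
\]
The norm of an $N\times N$ operator matrix is at most $N$ times the largest norm
of an entry and at most $\sqrt N$ times the largest norm of a row. So the four
terms have norms at most $0.13$, $0.3/\sqrt N\leq0.03$, $0.01$ and
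$2.1/(N-2.1)\leq0.03$.
\end{proof}

Now we dilate the operators $\Omega_{ij}$ to projections, in such a way that the
orthogonality condition of Lemma \ref{double} is satisfied.

\begin{prop}\label{fill}
Let $(\rho_i,\gamma_j)$ be a thin system on $F$ and let
$G=\bigoplus_{i\neq j}F$. There is a partial magic unitary $p$ on $F\oplus G$ such
that
\[
\sum_jp_{ij}=r_i\oplus\rho_i',\qquad\sum_ip_{ij}=c_j\oplus\gamma_j',\qquad
\rho_i'\gamma_i'=0
\]
for some projections $\rho_i',\gamma_j'$ on $G$.
\end{prop}

\begin{proof}
For $i\neq j$ let $E_{ij}$ be the projection onto the corresponding summand of
$G$. Put $E_{ii}=0$ and
\[
R_i=\sum_jE_{ij},\qquad C_j=\sum_iE_{ij},\qquad X_i=R_i+C_i.
\]
The $X_i$ are commuting projections, $\sum_iX_i=2I$ and $X_iX_j=E_{ij}+E_{ji}$ for
$i\neq j$.

Let $T\colon G\to F$ be the row with entries $\Omega_{ij}^{1/2}$ given by
Proposition \ref{Omega}. Then $TR_iT^*=r_i$ and $TC_jT^*=c_j$, so $TR_i$ and
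$TC_j$ are partial isometries. Denote their initial projections by $a_i\leq R_i$
and $b_j\leq C_j$ and define projections
\[
a=\sum_ia_i,\qquad b=\sum_jb_j,\qquad Y_i=X_i-a_i-b_i.
\]
We shall find a positive operator $\Theta$ on $G$ such that
\begin{equation}\label{Theta}
a\Theta=b\Theta=0\qquad\text{and}\qquad X_i\Theta X_i=Y_i\quad\text{for all }i.
\end{equation}

Since $TT^*=NI-s$, the operator $\omega=T^*(NI-s)^{-1}T$ is a projection. We have
$aT^*=\sum_iR_iT^*=T^*$, so $\omega\leq a$, and similarly $\omega\leq b$.
Moreover
\[
ab-\omega=\sum_{i,j}R_iT^*\left(\Omega_{ij}-r_i(NI-s)^{-1}c_j\right)TC_j.
\]
The row $(R_iT^*)_i$ and the column $(TC_j)_j$ are contractions, so
$\|ab-\omega\|\leq0.2$ by Proposition \ref{Omega}\eqref{O3}. By Lemma \ref{two}
the projection $P=I-a\vee b$ satisfies $0.8(I-P)\leq a+b$. Note that
$PX_i=PY_i$.

The projection $Y_i\leq X_i$ is orthogonal to $a_i$ and $b_i$. For $k\neq i$ the
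operator $X_ia_kX_i$ is $\Omega_{ki}$ acting on the summand $(k,i)$, and
$X_ib_kX_i$ is $\Omega_{ik}$ acting on the summand $(i,k)$. These summands are all
different, so $\|Y_i(a+b)Y_i\|\leq1.13/N$. Consequently
\begin{equation}\label{small}
\|(I-P)Y_i\|^2\leq\frac{1.13}{0.8N}<\frac1{64}.
\end{equation}

Let $\cY$ be the real Banach space of families $\zeta=(\zeta_i)_i$ of self-adjoint
operators on $G$ such that
\[
\zeta_i=Y_i\zeta_iY_i,\qquad X_j\zeta_iX_j=X_i\zeta_jX_i\quad(i\neq j),
\]
with the maximum norm. For $\zeta\in\cY$ put
\[
Z(\zeta)=\sum_i\zeta_i-\sum_{i<j}X_j\zeta_iX_j.
\]
The first sum lies between $\pm\|\zeta\|\sum_iX_i$. The terms of the second one
are supported by the mutually orthogonal projections $X_iX_j$. Hence
$\|Z(\zeta)\|\leq3\|\zeta\|$. Compressing to $X_k$ we get
\[
X_kZ(\zeta)X_k=\zeta_k+\sum_{i\neq k}X_k\zeta_iX_k-\sum_{i\neq k}X_k\zeta_iX_k
=\zeta_k.
\]
The formula $(\mathcal{T}\zeta)_i=X_iPZ(\zeta)PX_i$ defines a linear map
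$\mathcal{T}\colon\cY\to\cY$ and
\[
\zeta_i-(\mathcal{T}\zeta)_i=Y_i(I-P)Z(\zeta)Y_i+Y_iPZ(\zeta)(I-P)Y_i.
\]
By \eqref{small} this operator has norm at most $\frac34\|\zeta\|$. Thus
$\mathcal{T}$ is invertible and $\|\mathcal{T}^{-1}\|\leq4$.

For $i\neq j$ both $X_jY_iX_j$ and $X_iY_jX_i$ are equal to
$(I-\Omega_{ij})\oplus(I-\Omega_{ji})$ acting on the summands $(i,j)$ and $(j,i)$.
Therefore the operators
\[
\zeta^0_i=Y_i-X_iPX_i=Y_i(I-P)Y_i
\]
form an element $\zeta^0\in\cY$, and $\|\zeta^0\|<\frac1{64}$. The operator
$Z=Z(\mathcal{T}^{-1}\zeta^0)$ has norm less than $\frac{12}{64}$. So
$\Theta=P(I+Z)P$ is positive, and it satisfies \eqref{Theta} because
$X_i\Theta X_i=X_iPX_i+\zeta_i^0$.

The second condition in \eqref{Theta} says that
\[
R_i\Theta R_i=R_i-a_i,\qquad C_i\Theta C_i=C_i-b_i,\qquad R_i\Theta C_i=0.
\]
Let $K\colon G\to F\oplus G$ be the column with entries $T$ and $\Theta^{1/2}$.
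Then $R_iK^*KR_i=R_i$ and $C_jK^*KC_j=C_j$, so $p_{ij}=KE_{ij}K^*$ is a partial
magic unitary. Since $TR_i\Theta^{1/2}=Ta_i\Theta^{1/2}=0$, its $i$-th row adds up
to $r_i\oplus\rho_i'$ with $\rho_i'=\Theta^{1/2}R_i\Theta^{1/2}$. Likewise its
$j$-th column adds up to $c_j\oplus\gamma_j'$ with
$\gamma_j'=\Theta^{1/2}C_j\Theta^{1/2}$. Finally $\rho_i'\gamma_i'=0$ because
$R_i\Theta C_i=0$.
\end{proof}

\subsection{Moment matrices}\label{moment}

The next definition lists linear relations satisfied by the compressions of the
products $p_{ij}p_{kl}$ of entries of a magic unitary. Matrices of this kind were
used in \cite{ddn} to obtain obstructions to dilation.

\begin{defn}\label{defMom}
A \emph{moment matrix} over $B$ is a self-adjoint matrix
$M=[M_{ij,kl}]\in M_N\tens M_N\tens B$ such that, with $x_{ij}=M_{ij,ij}$,
\begin{enumerate}
  \item $M_{ij,il}=0$ for $j\neq l$ and $M_{ij,kj}=0$ for $i\neq k$,
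  \item $\sum_lM_{ij,kl}=x_{ij}$ for all $k$ and $\sum_kM_{ij,kl}=x_{ij}$ for all
  $l$,
  \item $\sum_jx_{ij}=I$ and $\sum_ix_{ij}=I$.
\end{enumerate}
We call $x=[x_{ij}]$ the \emph{diagonal} of $M$.
\end{defn}

Let $\Pi\in M_N$ be the projection onto the vectors whose coordinates add up to
zero, and let $F=\Pi\CC^N\tens\Pi\CC^N\tens H$. For a moment matrix $M$ put
\[
\Gamma=\left[M_{ij,kl}-x_{ij}x_{kl}\right].
\]
The sums of entries of $\Gamma$ over $k$ and over $l$ vanish, so $\Gamma$ is a
self-adjoint operator supported by $F$. We say that $M$ is \emph{non degenerate}
if $\Gamma$ is positive and invertible on $F$. In this case define
$y_{ij}\colon H\to F$ by $y_{ij}\xi=\Gamma^{1/2}(e_i\tens e_j\tens\xi)$. The row
and column sums of $[y_{ij}]$ vanish and $y_{ij}^*y_{kl}=\Gamma_{ij,kl}$. In
particular $x_{ij}-x_{ij}^2=y_{ij}^*y_{ij}$ is positive and invertible, so the
spectrum of $x_{ij}$ lies in $(0,1)$.

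Let $v_{ij}\colon H\to H\oplus F$ be the column with entries $x_{ij}$ and
$y_{ij}$. Then $v_{ij}^*v_{kl}=M_{ij,kl}$, so the range projections
\begin{equation}\label{first}
p^M_{ij}=v_{ij}x_{ij}^{-1}v_{ij}^*
\end{equation}
form a partial magic unitary on $H\oplus F$, whose compression to $H$ is $x$. Both
$\sum_jv_{ij}$ and $\sum_iv_{ij}$ are the inclusion of $H$. Hence the row and
column sums of $p^M$ are $I_H\oplus\rho_i$ and $I_H\oplus\gamma_j$, where
\[
\rho_i=\sum_jy_{ij}x_{ij}^{-1}y_{ij}^*,\qquad
\gamma_j=\sum_iy_{ij}x_{ij}^{-1}y_{ij}^*
\]
are projections on $F$. Clearly $\sum_i\rho_i=\sum_j\gamma_j$; as before we call
this operator $s$. The range projection
$\omega_{ij}=y_{ij}(y_{ij}^*y_{ij})^{-1}y_{ij}^*$ of $y_{ij}$ is dominated by
$\rho_i$ and by $\gamma_j$.

\begin{defn}
A moment matrix is \emph{thin} if it is non degenerate and the operators just
defined satisfy $\|s\|<2.1$ and $\|\rho_i\gamma_j-\omega_{ij}\|<0.2$ for all
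$i,j$.
\end{defn}

If $u$ is a magic unitary with entries in $M_m(B)$, then by its \emph{corner} we
mean the element of $M_N(B)$ formed by the upper left entries of the matrices
$u_{ij}$. From now on
\[
m=2+2(N-1)^2+N(N-1)^3.
\]

\begin{prop}\label{corner}
The diagonal of a thin moment matrix over $B$ is the corner of a magic unitary
with entries in $M_m(B)$.
\end{prop}

\begin{proof}
The projections $\rho_i,\gamma_j$ form a thin system on $F$. Let $p$ be the
partial magic unitary on $F\oplus G$ given by Proposition \ref{fill}. The matrix
$p^M+p$ on $H\oplus F\oplus G$ has row sums $I_{H\oplus F}\oplus\rho_i'$ and column
sums $I_{H\oplus F}\oplus\gamma_j'$. These are projections, so $p^M+p$ is a
partial magic unitary. Its compression to $H$ is $x$. Now apply Lemma
\ref{double} with $L=H\oplus F$.
\end{proof}

In the Appendix we construct non degenerate moment matrices $M(t)$ over $\CC$,
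for $0\leq t<1$, with the following properties (Proposition \ref{model}). Their
entries are polynomials in $t$, their diagonals are
$\left[t\delta_{ij}+\frac{1-t}N\right]$, they satisfy
\begin{equation}\label{bounds}
\|s\|\leq2.03,\qquad\|\rho_i\gamma_j-\omega_{ij}\|\leq0.15\quad\text{for all }i,j,
\end{equation}
and
\begin{equation}\label{zero}
M(0)_{ij,kl}=\frac1{N^2}+\frac1{N-1}
\Bigl(\delta_{ik}-\frac1N\Bigr)\Bigl(\delta_{jl}-\frac1N\Bigr).
\end{equation}

\begin{lem}\label{twist}
Let $p\in M_N(B)$ be a magic unitary and let $0\leq t<1$. Then
\[
M(t,p)_{ij,kl}=\sum_{a,b}M(t)_{ia,kb}\,p_{aj}p_{bl}
\]
is a non degenerate moment matrix over $B$ which has diagonal
$\left[tp_{ij}+\frac{1-t}NI\right]$ and satisfies \eqref{bounds}. Moreover
$M(0,p)=M(0)\tens I$.
\end{lem}

\begin{proof}
The relations of Definition \ref{defMom} and the formula for the diagonal follow
from those for $M(t)$, since the rows and columns of $p$ are partitions of unity.
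The last assertion follows from \eqref{zero} and the identities
$\sum_ap_{aj}=I$ and $\sum_ap_{aj}p_{al}=\delta_{jl}I$.

Let us mark the objects associated with $M(t)$ with the superscript $0$. The
unitary $U=\sum_{a,j}I\tens e_{aj}\tens p_{aj}$ commutes with
$\Pi\tens\Pi\tens I$ and $\Gamma=U^*(\Gamma^0\tens I)U$. So $M(t,p)$ is non
degenerate and
\[
x_{ij}=\sum_ax^0_{ia}p_{aj},\qquad Uy_{ij}=\sum_ay^0_{ia}\tens p_{aj}.
\]
It follows that
\[
U\rho_iU^*=\rho_i^0\tens I,\qquad
U\gamma_jU^*=\sum_a\gamma^0_a\tens p_{aj},\qquad
U\omega_{ij}U^*=\sum_a\omega^0_{ia}\tens p_{aj}.
\]
Therefore $\|s\|=\|s^0\|$ and
$\|\rho_i\gamma_j-\omega_{ij}\|\leq\max_a\|\rho^0_i\gamma^0_a-\omega^0_{ia}\|$.
\end{proof}

\subsection{The dilation theorem}\label{dilthm}

\begin{thm}\label{dilation}
Let $N\geq100$. For every $\eps>0$ there is $\eta>0$ with the following property.
Let $B$ be a unital $\cst$-algebra, let $e\in B$ be a positive contraction and let
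$q_{ij}\in B$ be self-adjoint contractions such that all the elements
\[
eq_{ij}-q_{ij}e,\qquad e(q_{ij}^2-q_{ij}),\qquad
e\Bigl(I-\sum_lq_{il}\Bigr),\qquad e\Bigl(I-\sum_kq_{kj}\Bigr)
\]
have norm at most $\eta$. Then there is a magic unitary with entries in $M_m(B)$
whose corner $x$ satisfies
\[
\Bigl\|x_{ij}-eq_{ij}-\frac1N(I-e)\Bigr\|\leq\eps\qquad\text{for all }i,j.
\]
\end{thm}

\begin{proof}
Suppose that this fails for some $\eps\in(0,1)$. Choose counterexamples
$B_\nu$, $e^{(\nu)}$, $q^{(\nu)}$ for $\eta=1/\nu$, $\nu=1,2,\ldots$ Let $e$ and
$q_{ij}$ be the classes of these sequences in $\prod B_\nu/\bigoplus B_\nu$ and let
$C$ be the unital $\cst$-algebra they generate. The element
$t=(1-\frac\eps4)e$ is central in $C$. Define a matrix over $C$ by
\[
M_{ij,kl}=M(0)_{ij,kl}I+
\sum_{a,b}\left(M(t)_{ia,kb}-M(0)_{ia,kb}I\right)q_{aj}q_{bl}.
\]
In an irreducible representation of $C$ the element $t$ becomes a number in
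$[0,1)$. If it is $0$, then $M$ becomes $M(0)\tens I$. Otherwise $q$ becomes a
magic unitary and, by the last assertion of Lemma \ref{twist}, $M$ becomes
$M(t,q)$. Equalities, positivity, invertibility and bounds on norms can all be
tested in irreducible representations. Hence $M$ is a non degenerate moment matrix
over $C$ which satisfies \eqref{bounds} and has diagonal
$x_{ij}=tq_{ij}+\frac1N(I-t)$. Note that
\begin{equation}\label{near}
\Bigl\|x_{ij}-eq_{ij}-\frac1N(I-e)\Bigr\|\leq\frac\eps2.
\end{equation}

Apply to the entries of $M$ a unital, $*$-preserving linear section
$C\to\prod B_\nu$ of the quotient map (it need not be continuous). The conditions
of Definition \ref{defMom} are affine, so we obtain moment matrices $M^{(\nu)}$
over $B_\nu$ which represent $M$. The self-adjoint operators $\Gamma^{(\nu)}$
represent $\Gamma$, so they are uniformly positive and invertible for large $\nu$.
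The operators $\rho_i$, $\gamma_j$ and $\omega_{ij}$ are obtained from a moment
matrix by algebraic operations, inverses and a square root. Therefore those of
$M^{(\nu)}$ represent those of $M$, and by \eqref{bounds} $M^{(\nu)}$ is thin for
large $\nu$. By Proposition \ref{corner} its diagonal is then the corner of a magic
unitary with entries in $M_m(B_\nu)$. In view of \eqref{near} this contradicts the
choice of our counterexamples.
\end{proof}

\section{Residual finite dimensionality and lifting}\label{rfd}

\subsection{Finite maps}

Let $A$ and $B$ be unital $\cst$-algebras. A map $\psi\colon A\to B$ will be called
\emph{finite} if $\psi(a)=S^*\sigma(a)S$, where $\sigma\colon A\to M_d(B)$ is a
$*$-homomorphism (not necessarily unital) for some $d$, and $S$ is a contractive
column with entries in $B$. Such a map is a completely positive contraction. The
following standard lemma allows us to deal only with generators.

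\begin{lem}\label{gener}
Let $A$ be generated by the entries of a unitary matrix $u$ and let $\pi$ be a
unital representation of $A$ on $H$. Let $\psi_k(a)=S_k^*\sigma_k(a)S_k$, where
$\sigma_k$ are representations of $A$ on Hilbert spaces $H_k$ and
$S_k\colon H\to H_k$ are contractions. If $\psi_k(u_{ij})\to\pi(u_{ij})$ weakly
(respectively in norm) for all $i,j$, then $\psi_k(a)\to\pi(a)$ strongly
(respectively in norm) for all $a\in A$.
\end{lem}

\begin{proof}
We use the same symbols for matrix amplifications. Since $\pi(u)$ is unitary, for
any unit vector $\xi$ we have $\la\psi_k(u)\xi,\pi(u)\xi\ra\to1$. This number is
bounded in modulus by $\|S_k\xi\|$, so $S_k^*S_k\to I$ strongly. Also
\[
\|\sigma_k(u)S_k\xi-S_k\pi(u)\xi\|^2\leq
2-2\,\mathrm{Re}\,\la\psi_k(u)\xi,\pi(u)\xi\ra\longrightarrow0
\]
and the same holds for $u^*$. The set of $a\in A$ such that
$\sigma_k(a)S_k-S_k\pi(a)\to0$ strongly is a closed subalgebra. It contains all
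$u_{ij}$ and $u_{ij}^*$, so it is equal to $A$. This gives the first statement.
Under the stronger assumption all the limits above are uniform in $\xi$.
\end{proof}

\subsection{From magic unitaries to biunitaries}

Let $N=n^2$. The relation between $A_s(n^2)$ and the quantum symmetries of $M_n$
provided by the Weyl matrices is well known (see \cite{behy}). We give the version
that we need.

Let $(w_a)_{a\in\ZZ_n^2}$ be the Weyl (clock and shift) unitaries in $M_n$, with
$w_0=I$. They form a basis of $M_n$, the product $w_aw_b$ is a multiple of
$w_{a+b}$, $\Tr w_a=0$ for $a\neq0$ and $\sum_aw_azw_a^*=n\Tr(z)I$ for all
$z\in M_n$. We label the rows and columns of magic unitaries by $\ZZ_n^2$, so that
their entries are labelled by $g=(a,b)\in\ZZ_n^4$. We put $W_g=w_a\tens w_b$ and
keep this symbol for $W_g\tens I$.

\begin{lem}\label{weyl}
Let $u$ be an $n\times n$ matrix of operators $u_{ij}\colon L_0\to L$ between
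Hilbert spaces and let
\[
V=\frac1{\sqrt n}\sum_{i,j}e_i\tens e_j\tens u_{ij}\colon
L_0\longrightarrow\CC^n\tens\CC^n\tens L.
\]
Then $u$ and $u^\top$ are unitary if and only if $V$ is an isometry and
$(W_gVV^*W_g^*)_g$ is a magic unitary.
\end{lem}

\begin{proof}
We have
\[
\sum_bW_{(0,b)}VV^*W_{(0,b)}^*=\sum_{i,k}e_{ik}\tens I\tens\sum_ju_{ij}u_{kj}^*.
\]
So the rows of $(W_gVV^*W_g^*)_g$ add up to $I$ if and only if $uu^*=I$. Similarly
its columns add up to $I$ if and only if $u^\top(u^\top)^*=I$. As $u^*u=I$ implies
$V^*V=I$, this proves necessity.

Conversely, orthogonality within a row gives $V^*W_{(0,b)}V=0$ for $b\neq0$.
Together with $V^*V=I$ this yields $V^*(I\tens z\tens I)V=\frac1n\Tr(z)I$ for all
$z\in M_n$, which means that $u^*u=I$. Using a column we get
$(u^\top)^*u^\top=I$.
\end{proof}

\begin{prop}\label{transfer}
Let $B\subset\B{H}$ be a unital $\cst$-algebra. Let $(x_g)_g$ be the corner of a
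magic unitary with entries in $M_m(M_n\tens M_n\tens B)$ and let
$v\in\CC^n\tens\CC^n\tens B$ be a contraction. Define $z_{ij}\in B$ by
\[
\frac1{\sqrt n}\sum_{i,j}e_i\tens e_j\tens z_{ij}=
\Bigl(\frac1{N^2}\sum_gW_g^*x_gW_g\Bigr)v.
\]
Then there are finite maps $A_u(n)\to B$ and $A_o(n)\to B$ which send the
generators to $z_{ij}$ and to $\frac12(z_{ij}+z_{ij}^*)$ respectively.
\end{prop}

\begin{proof}
Write $x_g=S^*p_gS$, where $(p_g)$ is a magic unitary on a $B$-space $H'$ and
$S\colon\CC^n\tens\CC^n\tens H\to H'$ is an isometry. Define $\chi$ by
$W_gW_h=\chi(g,h)W_{g+h}$. For $\zeta\in\ell^2(\ZZ_n^4,H')$ and
$\xi\in\CC^n\tens\CC^n\tens H$ put
\[
(P\zeta)(g)=p_g\zeta(g),\qquad(\tilde W_h\zeta)(g)=\chi(g,h)\zeta(g+h),\qquad
(\tilde S\xi)(g)=\frac1NSW_g\xi.
\]
By the cocycle identity $W_h\mapsto\tilde W_h$ extends to a unital representation
of $M_n\tens M_n$. So, after a change of basis in $\ell^2(\ZZ_n^4)$, we have
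$\ell^2(\ZZ_n^4,H')=\CC^n\tens\CC^n\tens L$ for a $B$-space $L$, with
$\tilde W_h=W_h$. The isometry $\tilde S$ satisfies
$\tilde SW_h=\tilde W_h\tilde S$. Hence $\tilde S=I\tens I\tens S_1$ for an
isometry $S_1\colon H\to L$. Moreover
$\tilde S^*P\tilde S=N^{-2}\sum_gW_g^*x_gW_g$.

The operator $\tilde W_hP\tilde W_h^*$ is multiplication by $g\mapsto p_{g+h}$, so
these operators form a magic unitary. Let $L_0$ be the range of $P$. By Lemma
\ref{weyl} the inclusion of $L_0$ into $\CC^n\tens\CC^n\tens L$ corresponds to
operators $u'_{ij}\colon L_0\to L$ such that $u'$ and ${u'}^\top$ are unitary. With
the contraction $S_0=P\tilde Sv\colon H\to L_0$ we have
$S_1^*u'_{ij}S_0=z_{ij}$.

Put $D=S_0S_1^*$ and consider the following operators on $L_0\oplus L$:
\[
o_{ij}=\begin{pmatrix}0&(u'_{ij})^*\\u'_{ij}&0\end{pmatrix},\qquad
J=\begin{pmatrix}(I-DD^*)^{1/2}&D\\D^*&-(I-D^*D)^{1/2}\end{pmatrix}.
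\]
The matrix $[o_{ij}]$ is a biunitary with self-adjoint entries. Since $J$ is
unitary, $[o_{ij}J]$ is a biunitary as well. They define $*$-homomorphisms of
$A_o(n)$ and $A_u(n)$ into a corner of a matrix algebra over $B$. Compress the
first by the column $\frac1{\sqrt2}(S_0,S_1)^\top$ and the second by the column
$(0,S_1)^\top$.
\end{proof}

\subsection{The main theorem}

We shall use two results of Arveson (\cite[Theorems 1 and 6]{arv}). First, the
convex hull of an approximate unit of an ideal $J$ in a $\cst$-algebra $B$ contains
an approximate unit which asymptotically commutes with every element of $B$.
Second, if $A$ is separable, then the set of unital completely positive maps
$A\to B/J$ which have a unital completely positive lift is closed under pointwise
norm convergence.

\begin{thm}\label{main}
Let $A$ be $A_u(n)$ or $A_o(n)$ with $n\geq10$, or $A_s(N)$ with $N\geq100$. Then
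\begin{enumerate}
  \item\label{m1} $A$ is residually finite dimensional,
  \item\label{m2} $A$ has the lifting property.
\end{enumerate}
\end{thm}

\begin{proof}
Let $u$ be the unitary matrix of generators of $A$. To a unital $*$-homomorphism
$\pi$ defined on $A$ we attach a magic unitary $p$ of size $N\geq100$ with entries
in $M_d\tens\pi(A)$. If $A=A_s(N)$, then $d=1$ and $p=\pi(u)$. Otherwise
$d=N=n^2$ and $p_g=W_gVV^*W_g^*$, where $V$ is the isometry associated with
$\pi(u)$ in Lemma \ref{weyl}. In this case
\begin{equation}\label{back}
\Bigl(\frac1{N^2}\sum_gW_g^*p_gW_g\Bigr)V=VV^*V=V.
\end{equation}
In all cases we label the entries of $p$ by a single letter $g$, and we omit
tensoring with the unit of $M_d$.

{\sc Ad \eqref{m1}.} Let $\pi$ be a faithful unital representation of $A$ on a
separable Hilbert space $H$. Choose positive contractions $f_k$ of finite rank
such that $f_k\to I$ strongly and $\|f_k\pi(a)-\pi(a)f_k\|\to0$ for all $a\in A$.
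Let $P_k$ be the range projection of $f_k$ and let $B_k=P_k\B{H}P_k$. This is a
finite dimensional $\cst$-algebra, and $P_k\to I$ strongly.

In $M_d\tens B_k$ consider $e=f_k$ and $q_g=P_kp_gP_k$. The rows and columns of $q$
add up to the unit $P_k$ and
\[
eq_g-q_ge=P_k(f_kp_g-p_gf_k)P_k,\qquad
e(q_g^2-q_g)=(f_kp_g-p_gf_k)(P_k-I)p_gP_k.
\]
Both expressions tend to $0$ in norm. By Theorem \ref{dilation}, for large $k$
there are magic unitaries with entries in $M_m(M_d\tens B_k)$ whose corners
$x^{(k)}$ satisfy
\[
\Bigl\|x^{(k)}_g-f_kp_gP_k-\frac1N(P_k-f_k)\Bigr\|\longrightarrow0.
\]
In particular $x^{(k)}_g\to p_g$ strongly.

This produces finite maps $\psi_k\colon A\to B_k$ such that
$\psi_k(u_{ij})\to\pi(u_{ij})$ weakly. For $A=A_s(N)$ they are given by the corners
themselves. In the other two cases we apply Proposition \ref{transfer} to $x^{(k)}$
and $v=P_kVP_k$, and use \eqref{back}. By Lemma \ref{gener} we have
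$\psi_k(a)\to\pi(a)$ strongly for all $a\in A$. Each $\psi_k$ is a compression of a
finite dimensional representation. So an element annihilated by all finite
dimensional representations is annihilated by $\pi$, and therefore is zero.

{\sc Ad \eqref{m2}.} Write $A=B/J$ with $B=\cst(\FF_\infty)$ and let $\pi$ be the
identity map of $A$. Since $B$ has the lifting property (\cite{kir}), it is enough
to lift $\pi$ to a unital completely positive map $A\to B$.

Lift the $p_g$ to self-adjoint contractions $q_g\in M_d\tens B$. Let $(f_k)$ be an
approximate unit of $J$ which asymptotically commutes with $B$. For $e=I-f_k$ all
the norms in the hypothesis of Theorem \ref{dilation} tend to $0$ as
$k\to\infty$. Since $e$ is equal to $I$ modulo $J$, we obtain magic unitaries with
entries in $M_m(M_d\tens B)$ whose corners converge in norm to $p$ modulo $J$.

As before we get finite maps $\psi_k\colon A\to B$ with
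$\psi_k(u_{ij})+J\to u_{ij}$ in norm; for $A_u(n)$ and $A_o(n)$ we use Proposition
\ref{transfer} with a contraction $v$ lifting $V$. By Lemma \ref{gener} we have
$\psi_k(a)+J\to a$ for all $a\in A$. Fix a state $\varphi$ of $A$. The maps
$\psi_k+\varphi(\,\cdot\,)(I-\psi_k(I))$ are unital and completely positive, and
modulo $J$ they converge pointwise to $\pi$. Hence $\pi$ has a unital completely
positive lift.
\end{proof}

\section{Consequences and remaining cases}\label{cons}

\subsection{Canonical Kac quotients}

For a positive invertible diagonal matrix $Q$ with entries $Q_1,\ldots,Q_n$ let
$A_u(Q)$ be the universal $\cst$-algebra generated by the entries of a matrix $v$
such that $v$ and $Q^{1/2}\overline{v}Q^{-1/2}$ are unitary, where
$\overline{v}=[v_{kl}^*]$ (\cite{vawa}). Its \emph{canonical Kac quotient} is the
quotient by the ideal $J$ of all $a$ such that $\tau(a^*a)=0$ for every tracial
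state $\tau$ (\cite[Appendix]{qbc}). In \cite[Section 4.4]{qbc} this quantum group
is identified as a free product. Theorem \ref{main} shows that the completion
which occurs is the full one, and that finite dimensional representations already
determine it.

\begin{cor}\label{kac}
Let $n_1,\ldots,n_r$ be the multiplicities of the eigenvalues of $Q$ and assume
that each of them is either $1$ or at least $10$. Then $J$ is the intersection of
the kernels of all finite dimensional representations of $A_u(Q)$, and $A_u(Q)/J$
is the full unital free product $A_u(n_1)*\cdots*A_u(n_r)$.
\end{cor}

\begin{proof}
Let $J_0$ be the ideal generated by the $v_{kl}$ with $Q_k\neq Q_l$ and let $J_1$
be the intersection in the statement. Clearly $J\subset J_1$.

Let $\tau$ be a tracial state and $t_{kl}=\tau(v_{kl}^*v_{kl})$. The matrices
$[t_{kl}]$ and $[t_{kl}Q_k/Q_l]$ are doubly stochastic, so
\[
\sum_{k,l}t_{kl}\Bigl(\frac{Q_k}{Q_l}-1-\log\frac{Q_k}{Q_l}\Bigr)=0.
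\]
All terms are non negative, so $t_{kl}=0$ whenever $Q_k\neq Q_l$. Thus
$J_0\subset J$.

Comparing generators and relations we see that $A_u(Q)/J_0$ is the free product in
the statement. Its factors are residually finite dimensional by Theorem \ref{main}
($A_u(1)$ is commutative). Full unital free products preserve this property
(\cite[Theorem 3.2]{el}), so $J_1\subset J_0$.
\end{proof}

\subsection{Almost periodic elements}

Let $A$ be one of the algebras of Theorem \ref{main}, with its comultiplication
$\Delta$. Let $D$ be the $c_0$-direct sum of the algebras $\B{H_\pi}$ over the
classes of finite dimensional irreducible representations $\pi$ of $A$. The tensor
product $(\pi\tens\pi')\circ\Delta$ defines a comultiplication $\Delta_D$ such that
$K=(D,\Delta_D)$ is a discrete quantum group (cf.~\cite[Section 2.3]{chir}). Up to
the conventions for duality, $K$ is obtained from $(A,\Delta)$ by passing to the
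dual, then to its Bohr compactification, and to the dual again.

The canonical map $A\to\M{D}=\prod_\pi\B{H_\pi}$ intertwines the comultiplications.
By the universal property of the Bohr compactification
(\cite[Theorem 3.1]{qbc}) its range consists of almost periodic elements for $K$.
Theorem \ref{main} says that its kernel is trivial. So we have

\begin{cor}
The canonical morphism $A\to\AP(K)$ is injective. In particular, for $n\geq10$
there is an $n$-dimensional admissible unitary representation of a discrete
quantum group whose matrix elements generate the full $\cst$-algebra $A_u(n)$.
\end{cor}

\subsection{Stability}

The case $e=I$ of Theorem \ref{dilation} shows that an approximate magic unitary
is an approximate direct summand of an exact one. The dimension grows by the
factor $m$, which does not depend on the accuracy.

\begin{cor}
Let $N\geq100$. For every $\eps>0$ there is $\eta>0$ such that for every $d$ the
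following holds. If self-adjoint contractions $q_{ij}\in M_d$ satisfy the relations
of a magic unitary up to $\eta$ in the operator norm, then there are a magic
unitary $u$ with entries in $M_{md}$ and an isometry $S\colon\CC^d\to\CC^{md}$ such
that $\|u_{ij}S-Sq_{ij}\|\leq\eps$ for all $i,j$.
\end{cor}

\begin{proof}
With $x_{ij}=S^*u_{ij}S$ we have
\[
(u_{ij}S-Sq_{ij})^*(u_{ij}S-Sq_{ij})=x_{ij}-x_{ij}q_{ij}-q_{ij}x_{ij}+q_{ij}^2.
\]
The norm of this operator is at most $3\|x_{ij}-q_{ij}\|+\eta$. Apply Theorem
\ref{dilation} with $e=I$.
\end{proof}

\subsection{Small sizes}

The bound $N\geq100$ is used only in the estimates of Subsection \ref{thin} and of
the Appendix, and we have not tried to optimize it. The restriction on $n$ comes
solely from the substitution $N=n^2$. The contraction argument in Proposition
\ref{fill} does, however, break down for small $N$.

\begin{question}
Does Theorem \ref{main} hold for $3\leq n\leq9$ and $5\leq N\leq99$?
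\end{question}

\appendix

\section{A path of scalar moment matrices}

Here we construct the matrices $M(t)$ used in Subsection \ref{moment}.

\begin{prop}\label{model}
Let $N\geq100$. There are non degenerate moment matrices $M(t)$ over $\CC$, for
$0\leq t<1$, whose entries are polynomials in $t$, whose diagonals are
$x_{ij}=t\delta_{ij}+\frac{1-t}N$ and which satisfy \eqref{bounds} and
\eqref{zero}.
\end{prop}

\begin{proof}
Put
\[
\kappa=\frac N{N-1},\qquad\beta=\frac{1-t}N,\qquad\alpha=1-(N-1)\beta.
\]
Thus $x_{ii}=\alpha\in[\frac1N,1)$ and $x_{ij}=\beta>0$ for $i\neq j$.

Let $\cH$ be the space of $N\times N$ matrices with zero diagonal, with the
Hilbert--Schmidt inner product. Writing $f$ for a vector with $\sum_af_a=0$, we
decompose $\cH$ into the following orthogonal subspaces:
\begin{itemize}
  \item[$\cH_0$:] matrices which are constant off the diagonal,
  \item[$\cH_1$:] matrices $(f_a+f_b)_{a\neq b}$, of squared norm
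  $2(N-2)\|f\|^2$,
  \item[$\cH_2$:] symmetric matrices with zero row sums,
  \item[$\cH_3$:] antisymmetric matrices with zero row sums,
  \item[$\cH_4$:] matrices $(f_a-f_b)_{a\neq b}$, of squared norm $2N\|f\|^2$.
\end{itemize}
They are irreducible and pairwise inequivalent under the group generated by
transposition and by simultaneous permutations of rows and columns. Let $P_\nu$ be
the projection onto $\cH_\nu$ and define
\[
\Xi=\kappa\alpha P_0+2\kappa\alpha P_1+\lambda P_2+\kappa P_3,\qquad
\lambda=\frac{N-2-2\kappa\alpha}{N-3}.
\]
We have $0<\lambda\leq\kappa$, with equality for $t=0$. The range of $\Xi$ has
dimension $(N-1)^2$. Put
\[
y_{ij}=\sqrt\beta\;\Xi^{1/2}e_{ij}\quad(i\neq j),\qquad
y_{ii}=-\sum_{j\neq i}y_{ij}=-\sum_{j\neq i}y_{ji}.
\]
The last equality holds because $\sum_{j\neq i}(e_{ij}-e_{ji})\in\cH_4$. We set
\[
M(t)_{ij,kl}=x_{ij}x_{kl}+\la y_{ij},y_{kl}\ra.
\]
These numbers are real and depend polynomially on $t$.

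\emph{$M(t)$ is a non degenerate moment matrix.} The row and column sums of
$[y_{ij}]$ vanish and the $y_{ij}$ span a space of dimension $(N-1)^2$. By symmetry
under transposition it is therefore enough to prove that
\begin{equation}\label{rowgram}
\la y_{ij},y_{il}\ra=\delta_{jl}x_{ij}-x_{ij}x_{il}.
\end{equation}
Both sides have zero sums over $j$ and over $l$, so we may assume that
$j,l\neq i$.

Let $\xi_i=(N-1)^{-1/2}\sum_{j\neq i}e_{ij}$ and let $w=\sum_{j\neq i}w_je_{ij}$ be
a unit vector with $\sum_jw_j=0$. The symmetric and antisymmetric parts of each of
these vectors have squared norm $\frac12$. The vector $\xi_i$ is orthogonal to
$\cH_2\oplus\cH_3$ and $\|P_0\xi_i\|^2=\frac1N$. Hence
$\|P_1\xi_i\|^2=\frac{N-2}{2N}$ and $\la\Xi\xi_i,\xi_i\ra=\alpha$.

Next, $P_0w=0$ and the inner product of $w$ with $(f_a\pm f_b)_{a\neq b}$ is
$\pm\sum_jw_j\overline{f_j}$. Thus $\|P_1w\|^2=\frac1{2(N-2)}$ and
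$\|P_4w\|^2=\frac1{2N}$. It follows that the symmetric and the antisymmetric part
of $w$ contribute to $\la\Xi w,w\ra$ the amounts
\[
\frac{2\kappa\alpha+(N-3)\lambda}{2(N-2)}=\frac12\qquad\text{and}\qquad
\kappa\,\frac{N-1}{2N}=\frac12.
\]
Finally, averaging over the permutations which fix $i$ shows that $\Xi\xi_i$ is
orthogonal to $w$. Altogether
\begin{equation}\label{form}
\la\Xi\xi_i,\xi_i\ra=\alpha,\qquad\la\Xi\xi_i,w\ra=0,\qquad\la\Xi w,w\ra=1,\qquad
\la\Xi w,w^\top\ra=0.
\end{equation}
Let $R_i$ be the projection of $\cH$ onto the $i$-th row and $R_i^0$ the projection
onto $\CC\xi_i$. The first three formulas say that
$R_i\Xi R_i=R_i-(1-\alpha)R_i^0$. Hence
$\la y_{ij},y_{il}\ra=\beta\delta_{jl}-\beta^2$ for $j,l\neq i$, which is
\eqref{rowgram}.

\emph{The bounds \eqref{bounds}.} Our vectors $y_{ij}$ have the same Gram matrix
as those of Subsection \ref{moment}, so we may use them to compute $\rho_i$,
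$\gamma_j$ and $\omega_{ij}$. The projection $\rho_i$ has as its range the span of
$y_{i1},\ldots,y_{iN}$, which has dimension $N-1$. By the formula for
$R_i\Xi R_i$,
\[
\rho_i=\Xi^{1/2}\left(R_i+(\alpha^{-1}-1)R_i^0\right)\Xi^{1/2}.
\]
Since $\sum_iR_i=I$ and $\sum_iR_i^0\leq I-P_2-P_3$, we get
\[
s\leq\kappa P_0+2\kappa P_1+\lambda P_2+\kappa P_3\leq\kappa(I+P_1).
\]
In particular $\|s\|\leq2\kappa\leq2.03$.

By \eqref{form} the ranges of $\rho_i-\omega_{ii}$ and $\gamma_i-\omega_{ii}$ are
spanned by the vectors $\Xi^{1/2}w$ and $\Xi^{1/2}w^\top$ respectively, with $w$ as
above. Polarizing the last formula in \eqref{form} we see that these ranges are
orthogonal. So $\rho_i\gamma_i=\omega_{ii}$.

For $i\neq j$ we use the Hilbert--Schmidt norm. Each $\omega_{ij}$ has rank one, so
$\|\rho_i\gamma_j-\omega_{ij}\|_2^2=\Tr(\rho_i\gamma_j)-1$. As $\Tr s=N(N-1)$, we
obtain
\[
\sum_{i,j}\|\rho_i\gamma_j-\omega_{ij}\|_2^2=\Tr(s^2)-N^2
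\leq\kappa\Tr s+\kappa\Tr(sP_1)-N^2\leq2\kappa^2(N-1)=2\kappa N.
\]
By symmetry the $N(N-1)$ terms with $i\neq j$ are equal. Each of them is therefore
at most $2\kappa/(N-1)<0.15^2$.

\emph{The value at $t=0$.} Consider the compression to $\cH$ of the projection
$z\mapsto\Pi z\Pi$ of $M_N$. By symmetry it is a scalar on each $\cH_\nu$. This
scalar is $1$ on $\cH_2$ and $\cH_3$, and $0$ on $\cH_4$. The matrix with all off
diagonal entries equal to $1$ is mapped to $-\Pi$, so the scalar on $\cH_0$ is
$\frac1N$. The matrix $(f_a+f_b)_{a\neq b}$ is mapped to
$-2\Pi\,\mathrm{diag}(f)\,\Pi$, whose squared norm is $4(1-\frac2N)\|f\|^2$, so the
scalar on $\cH_1$ is $\frac2N$. Hence for $t=0$ the operator $\Xi$ is $\kappa$
times this compression. As $\beta\kappa=\frac1{N-1}$ for $t=0$, we find that
\[
\la y_{ij},y_{kl}\ra=\frac1{N-1}
\Bigl(\delta_{ik}-\frac1N\Bigr)\Bigl(\delta_{jl}-\frac1N\Bigr)
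\]
whenever $i\neq j$ and $k\neq l$. Both sides have zero sums over $j$ and over $l$,
so the formula holds for all indices. This is \eqref{zero}.
\end{proof}

\end{document}
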